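\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\D}{\mathcal D}
\newcommand{\GG}{\G\backslash G}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Per}{\operatorname{Per}}

\begin{document}
\title[Spanning sets of arbitrary type]{Spanning sets for automorphic forms of arbitrary type and periods along closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a lattice in a simple Lie group $G$ of real rank one, not locally isomorphic to $SL(2,\R)$. We prove that relative Poincar\'e series associated to closed geodesics span the spaces of cusp forms, holomorphic or not, for every finite--dimensional representation of the maximal compact subgroup. This completes a program of Foth and Katok. The proof combines a Livshitz theorem with holonomy and the solenoidal injectivity of the X-ray transform with coefficients in any homogeneous bundle. We obtain the same injectivity in variable negative curvature, for all Hermitian line bundles in dimension at least three and for all tensor bundles in dimension three.
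\end{abstract}
\maketitle

\section*{Introduction}

Let $G$ be a connected simple Lie group of real rank one with finite center, $K$ a maximal compact subgroup, and $\G$ a lattice in $G$. Automorphic forms whose type is a representation $(\tau,V)$ of $K$ are sections of a homogeneous vector bundle over $\GG/K$, and can be integrated along closed geodesics. These periods are dual to relative Poincar\'e series. S.~Katok \cite{K} proved that for Fuchsian groups such series span the holomorphic cusp forms. Foth and Katok \cite{FK} proposed a program for all $G$ and $\tau$ in three steps: construct the series, prove a period formula, and show that cusp forms are not coboundaries of the frame flow. They treated scalar holomorphic forms on $SU(n,1)$, where the last step rests on the Cauchy--Riemann equations.

We carry out the program in general. Let $\mathcal S$ be any finite--dimensional space of bounded automorphic forms of type $\tau$, for instance the cusp forms with a given infinitesimal character. To a loxodromic $\g\in\G$ and a vector $e\in V$ we associate a relative Poincar\'e series, and denote its projection to $\mathcal S$ by $\Theta_{\g,e}$ (\S\ref{series}). For scalar holomorphic forms of large weight no projection is needed. Our main result is the following.

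\begin{theorem}\label{main}
Suppose that $G$ is not locally isomorphic to $SL(2,\R)$. Then for every $\G$, $\tau$ and $\mathcal S$ the forms $\Theta_{\g,e}$ span $\mathcal S$. For every $L$, those for which $\g$ has translation length at least $L$ already span $\mathcal S$.
\end{theorem}

The period along a closed geodesic has to be corrected by a phase which compensates for its holonomy. The series written in \cite{FK} require trivial holonomy, and for some lattices this never occurs (\S\ref{ball}). Knevel \cite{Kn}, who works with holomorphic super cusp forms on the ball, uses all Fourier modes in a fixed interval, so that the number of his series per geodesic grows with the length. We use only the lowest mode, and need at most $\dim V$ series per geodesic.

Theorem \ref{main} follows from a geometric statement which is not confined to symmetric spaces. Let $\D$ denote covariant differentiation along the geodesic flow on the unit tangent bundle $SM$. The remaining terms are defined in \S\ref{defs}.

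\begin{theorem}\label{tomo}
Let $\dim M\ge3$, and let $E\to M$ be one of the following:
\begin{enumerate}
\item[(a)] a homogeneous bundle over $M=\GG/K$, with its canonical connection;
\item[(b)] a Hermitian line bundle with any unitary connection, or more generally a projectively flat unitary bundle, over a closed negatively curved manifold;
\item[(c)] a tensor or spinor bundle, with the Levi-Civita connection, over a closed negatively curved three--manifold.
\end{enumerate}
Let $f$ be a regular section of $E$ over $SM$ of degree at most $m$ whose periods along closed geodesics are bounded. Then $f=\D u$ for a section $u$ of degree at most $m-1$. In particular, every non--zero regular section of $E$ over $M$ has unbounded periods.
\end{theorem}

\begin{corollary}\label{kahler}
Let $E$ be any holomorphic Hermitian line bundle over a closed negatively curved K\"ahler manifold $M$ of complex dimension at least two. Then the holomorphic sections dual to the periods along closed geodesics span $H^0(M,E)$.
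\end{corollary}

For the trivial line bundle Theorem \ref{tomo} is due to Croke and Sharafutdinov \cite{CS}, following Guillemin and Kazhdan \cite{GK}. For unitary bundles over closed negatively curved manifolds, Guillarmou, Paternain, Salo and Uhlmann \cite{GPSU} showed that the only obstruction to solenoidal injectivity is the existence of twisted conformal Killing tensors. They excluded these when the curvature of the bundle is small, and asked for other conditions excluding them in dimension at least three. Ceki\'c and Lefeuvre \cite{CL} proved that such tensors are absent for generic connections. Neither result applies to a prescribed bundle of large curvature, such as the bundles of automorphic forms. Proposition \ref{ckt} removes the obstruction in cases (a)--(c), with no assumption of smallness or genericity. Some hypothesis on $E$ is necessary (\S\ref{end}).

In \S\ref{s1} we define the periods and the series and prove the period formula. In \S\ref{s2} we prove a Livshitz theorem for sections with bounded periods. In \S\ref{s3} we study the cohomological equation and prove the results above.

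\section{Periods and relative Poincar\'e series}\label{s1}

\subsection{Definitions}\label{defs}
Let $X$ be a complete simply connected manifold of dimension $d$ with sectional curvatures in $[-b^2,-a^2]$, $a>0$. Let $\G$ act on $X$ by isometries, and put $M=\G\backslash X$. Let $E$ be a $\G$--equivariant Hermitian bundle over $X$ with a unitary connection. We work in one of two settings.
\begin{enumerate}
\item[(S)] $X=G/K$, $\G$ is a lattice in $G$, and $E=G\times_KV$ has its canonical connection, where $\tau$ is unitary.
\item[(C)] $M$ is a closed manifold, $\G=\pi_1(M)$, and $E$ is arbitrary.
\end{enumerate}
A \emph{section over $SM$} is a $\G$--equivariant section of the pull--back of $E$ to $SX$. It has \emph{degree at most $m$} if its restriction to each unit sphere is a polynomial of degree at most $m$. Degree $0$ means that it is a section over $M$, and degree $-1$ means that it vanishes.

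Let $\varphi_t$ be the geodesic flow and $P_t$ the parallel transport along its orbits. Then
\[
(T_tf)(v)=P_t^{-1}f(\varphi_tv)
\]
is a unitary group on the $L^2$ sections over $SM$, with generator $\D$.

In the setting (S), let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. Let $A=\{a_t\}$ be the one--parameter group generated by a unit vector of $\mathfrak p$, and $W$ its centralizer in $K$. Sections over $M$ are functions $F:\GG\to V$ with $F(gk)=\tau(k)^{-1}F(g)$ for $k\in K$. Sections over $SM=\GG/W$ satisfy the same condition for $k\in W$. The group $T_t$ is right translation by $a_t$, that is, the frame flow.

We call a smooth section \emph{regular} if all its derivatives are bounded, and \emph{$L^2$--smooth} if they are all in $L^2$. In (S) this refers to left--invariant derivatives on $G$. In (C) both words just mean smooth.

Let $\g\in\G$ be loxodromic, with translation length $\ell>0$ and axis $c$, so that $\g c(t)=c(t+\ell)$. For a section $f$ over $SM$ put
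\[
f_c(t)=P_t^{-1}f(\dot c(t))\in E_{c(0)} .
\]
Then $f_c(t+\ell)=hf_c(t)$, where the unitary map $h=P_\ell^{-1}\circ\g$ is the \emph{holonomy} of $\g$. Write $h=e^{iH}$, with $H$ self--adjoint and with spectrum in $(-\pi,\pi]$. The \emph{period} of $f$ is
\begin{equation}\label{per}
\Per_\g f=\int_0^\ell e^{-itH/\ell}f_c(t)\,dt .
\end{equation}
The integrand is $\ell$--periodic, and $|\Per_\g f|$ does not depend on the origin chosen on the axis. If $h=1$, this is the usual integral over the closed geodesic. We say that $f$ has \emph{bounded periods} if $\sup_\g|\Per_\g f|<\infty$, the supremum being over all loxodromic $\g\in\G$.

If $f=\D u$ with $u$ bounded, integration by parts gives
\begin{equation}\label{conv}
|\Per_\g f|=\Bigl|\frac{H}{\ell}\int_0^\ell e^{-itH/\ell}u_c(t)\,dt\Bigr|\le\pi\|u\|_\infty .
\end{equation}
So for compact $M$ the converse of Theorem \ref{tomo} also holds.

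\subsection{The relative Poincar\'e series}\label{series}
Consider the setting (S). A \emph{bounded automorphic form of type $\tau$} is a bounded smooth section over $M$ which is finite under the center of $U(\mathfrak g)$. All cusp forms are of this kind. Let $\mathcal S$ be a finite--dimensional space of such forms, with the inner product of $L^2(\GG)$.

A \emph{kernel} for $\mathcal S$ is a continuous integrable function $\Phi:G\to\operatorname{End}V$ such that
\[
\Phi(kyk')=\tau(k)\Phi(y)\tau(k'),\qquad F(x)=\int_G\Phi(y)F(xy)\,dy
\]
for all $k,k'\in K$ and $F\in\mathcal S$. Apply Harish-Chandra's theorem \cite[Theorem 1]{HC} to the vector--valued function formed by a basis of $\mathcal S$. It gives $\alpha\in C_c^\infty(G)$ with $F(x)=\int\alpha(y)F(xy)\,dy$ for all $F\in\mathcal S$. Hence the elements of $\mathcal S$ are regular. Moreover,
\[
\Phi(y)=\int_K\!\int_K\tau(k)\,\alpha(k^{-1}yk'^{-1})\,\tau(k')\,dk\,dk'
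\]
is a compactly supported kernel.

Fix any kernel $\Phi$. A loxodromic element can be written as $\g=ga_\ell wg^{-1}$ with $w\in W$. Then $F_c(t)=F(ga_t)$, and the holonomy is $\tau(w)=e^{iH}$. For $e\in V$ put
\[
q_0(x)=\int_0^\ell\Phi(a_{-t}g^{-1}x)^*e^{itH/\ell}e\,dt,\qquad q(x)=\sum_{j\in\mathbb Z}q_0(\g^jx).
\]
The function $q_0$ is integrable on $G$ and has type $\tau$. Since $a_{-t}g^{-1}\g=wa_{\ell-t}g^{-1}$, the $\g$--invariant function $q$ is given by the same integral taken over $\R$. The \emph{relative Poincar\'e series}
\[
\Theta(x)=\sum_{\delta\in\la\g\ra\backslash\G}q(\delta x)=\sum_{\delta\in\G}q_0(\delta x)
\]
converges absolutely in $L^1(\GG)$. Let $\Theta_{\g,e}$ be its projection to $\mathcal S$, that is, the element of $\mathcal S$ having the same inner product with every $F\in\mathcal S$. Unfolding the sum and using the reproducing property, we obtain the \emph{period formula}
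\begin{equation}\label{formula}
(F,\Theta_{\g,e})=\int_G\la F,q_0\ra=\int_0^\ell\la F(ga_t),e^{itH/\ell}e\ra\,dt=\la\Per_\g F,e\ra .
\end{equation}
In particular, $\Theta_{\g,e}$ does not depend on $\Phi$.

\begin{remark}
Let $He=\theta e$. The function $\la F_c(t),e\ra$ has Fourier frequencies $(\theta+2\pi r)/\ell$, $r\in\mathbb Z$. For $j\ge2$, the period along $\g^j$ extracts a frequency of absolute value at most $\pi/j\ell$, and the only such frequency which can occur is $\theta/\ell$. So $\Theta_{\g^j,e}$ equals $j\Theta_{\g,e}$ or $0$, and primitive elements suffice in the first assertion of Theorem \ref{main}.
\end{remark}

\subsection{The complex hyperbolic space}\label{ball}
This example is not used in the proofs. Let $G=SU(n,1)$, with curvature in $[-4,-1]$. Let $\mathcal S$ be the space of holomorphic cusp forms on the ball with automorphy factor $j(g,z)^k$, $k>2n$, in the notation of \cite{FK}. We may take for $\Phi$ the Bergman kernel. The series are then holomorphic and integrable, so they lie in $\mathcal S$ by Satake's theorem.

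Let $\xi_+$ and $\xi_-$ be the null eigenvectors of $\g$, with eigenvalues $\lambda$ and $\bar\lambda^{-1}$, where $|\lambda|=e^\ell$. Euler's beta integral gives, up to a non--zero constant,
\[
q(z)=\la z,\xi_+\ra^{-\frac k2-\frac{i\theta}{2\ell}}\,\la z,\xi_-\ra^{-\frac k2+\frac{i\theta}{2\ell}},\qquad e^{i\theta}=(\lambda/|\lambda|)^k .
\]
For $\theta=0$ this is the function $Q^{-k/2}$ of \cite{FK}, where $Q(z)=\la z,\xi_+\ra\la z,\xi_-\ra$. In general
\[
Q(\g z)=(\lambda/\bar\lambda)\,j(\g,z)^2Q(z),
\]
so $Q^{-k/2}$ is automorphic for $\g$ only if $\lambda^k$ is real.

This may fail for every $\g$ and $k$. Let $\G$ be contained in the norm one group of a division algebra of odd prime degree $n+1$ with an involution of the second kind. Then the reduced characteristic polynomial of $\g^k$ is irreducible over the center. If $\lambda^k$ were real, both $\lambda^k$ and $\lambda^{-k}$ would be roots. By irreducibility the set of roots would be stable under inversion. As the degree is odd, $\pm1$ would be a root, a contradiction.

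\section{The Livshitz theorem for sections with bounded periods}\label{s2}

The following version of Livshitz's theorem \cite{L} holds in both settings and in every dimension.

\begin{theorem}\label{liv}
A regular section $f$ over $SM$ with bounded periods equals $\D u$ for an $L^2$--smooth section $u$.
\end{theorem}

The proof occupies this section. We write $|xy|$ for the distance in $X$, and $C$ for constants which may depend on $f$.

\subsection{Integrals along segments}
If $c$ is the unit speed geodesic from $x$ to $y$, put
\[
N(x,y)=\Bigl|\int_0^{|xy|}P_t^{-1}f(\dot c(t))\,dt\Bigr| .
\]
This function is $\G$--invariant, and $N(x,y)\le\|f\|_\infty|xy|$. The next lemma is a twisted form of an estimate familiar from \cite{BG}.

\begin{lemma}\label{lip}
$|N(x,y)-N(x',y')|\le C(1+|xx'|+|yy'|)$.
\end{lemma}

\begin{proof}
The norm of the integral does not depend on the fiber to which it is transported. Reversing geodesics, it is therefore enough to treat $x=x'$. The function $N(x,\cdot)$ is bounded on the unit ball about $x$, and its radial Lipschitz constant is at most $\|f\|_\infty$. It remains to bound its derivative along the sphere of radius $T\ge1$.

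Let $c_s$ be a variation through unit speed geodesics issuing from $x$, whose Jacobi field satisfies $|J(T)|=1$. The comparison theorems give
\[
|J(t)|\le\frac{\sinh at}{\sinh aT},\qquad |J'(t)|\le b\coth(bt)\,|J(t)| .
\]
So both are at most $Ce^{-a(T-t)}$. Since $f$, its first derivative and the curvature of $E$ are bounded,
\[
\Bigl|\frac{\partial}{\partial s}P_t^{-1}f(\dot c_s(t))\Bigr|\le C\Bigl(|J(t)|+|J'(t)|+\int_0^t|J|\Bigr)\le Ce^{-a(T-t)} .
\]
The integral of this over $[0,T]$ is bounded independently of $T$.
\end{proof}

\subsection{From closed geodesics to arbitrary segments}
Fix $o\in X$. To estimate the integral over a segment, we close the segment up by a very long run along a fixed closed geodesic. The run contributes a bounded amount, and it makes the phase in (\ref{per}) negligible on the segment. The choice of the closing element is the usual ping--pong device, cf.\ \cite{AMS}.

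\begin{lemma}\label{bdd}
If $f$ has bounded periods, then $\sup_{\delta\in\G}N(o,\delta o)<\infty$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $\g$ be loxodromic, with axis $c$ and holonomy $h$, and put $I=\int_0^\ell f_c(t)\,dt$. If $he=e$, then
\[
\la\Per_{\g^j}f,e\ra=j\la I,e\ra\qquad(j\ge1).
\]
Hence $I$ is orthogonal to $\ker(h-1)$, and $I=(h-1)e'$ for some $e'$. It follows that $\int_0^{j\ell}f_c=(h^j-1)e'$ is bounded in $j$. So $N(c(0),c(t))$ is bounded for $t\ge0$. By Lemma \ref{lip} and the convexity of the distance,
\begin{equation}\label{axis}
N(o,y)\le C_\g\qquad\text{for all }j\ge0\text{ and }y\in[o,\g^jo].
\end{equation}

\textbf{Step 2.} Choose loxodromic elements $\g_1,\g_2,\g_3\in\G$ with six distinct fixed points at infinity. Consider the six sequences $(\g_r^{\pm j}o)_{j\ge0}$. The Gromov products at $o$ of points from two different sequences are bounded. By hyperbolicity there is $D_0$ such that any point of $X$ has Gromov product greater than $D_0$ with points of at most one sequence. Thus for each $\delta\in\G$ there is $r\in\{1,2,3\}$ with
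\[
(\delta^{-1}o\,|\,\g_r^jo)_o\le D_0,\qquad(\delta o\,|\,\g_r^{-j}o)_o\le D_0\qquad\text{for all }j\ge0 .
\]

Put $\g=\delta\g_r^j$. The $\g$--invariant broken geodesic with vertices
\[
\dots,\ o,\ \delta o,\ \g o,\ \g\delta o,\ \dots
\]
has Gromov product at most $D_0$ at every vertex. By the local--to--global principle there are constants $L_0$ and $D$, independent of $\delta$ and $j$, with the following property. If all sides are longer than $L_0$, the broken geodesic stays within distance $D$ of a geodesic $c$, and its vertices project to $c$ in order.

We may assume that $|o\,\delta o|>L_0$, and we take $j$ large. Then $\g$ is loxodromic with axis $c$. The points $o,\delta o,\g o$ project to $c(0),c(t_1),c(\ell)$, where $0<t_1<\ell$. We have $t_1\le|o\,\delta o|$, while $\ell\to\infty$ as $j\to\infty$.

\textbf{Step 3.} Split the integral (\ref{per}) at $t_1$. Since $\|H\|\le\pi$, the part over $[0,t_1]$ differs from $\int_0^{t_1}f_c$ by at most $\pi t_1^2\|f\|_\infty/\ell$. This tends to zero as $j\to\infty$.

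For $t\in[t_1,\ell]$, the point $c(t)$ is within distance $D$ of $\delta[o,\g_r^jo]$. By (\ref{axis}) and Lemma \ref{lip}, we get $|\int_{t_1}^tf_c|\le C$, uniformly in $\delta$, $j$ and $t$. Integrating by parts, we see that the part of (\ref{per}) over $[t_1,\ell]$ has norm at most $(1+\pi)C$. Therefore, for large $j$,
\[
N(c(0),c(t_1))\le|\Per_\g f|+(1+\pi)C+1 .
\]
The right side is bounded independently of $\delta$. One more application of Lemma \ref{lip} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{liv}}
Let $\rho(x)$ be the distance from $x$ to $\G o$. By Lemmas \ref{lip} and \ref{bdd},
\[
N(x,y)\le C(1+\rho(x)+\rho(y)).
\]
In (C) the function $\rho$ is bounded. In (S) it lies in $L^2(M)$, because the volume of the cusps decays exponentially with the depth \cite{GR}. Hence the sections $S_t=\int_0^tT_sf\,ds$, $t>0$, are bounded in $L^2$.

Let $-u$ be a weak limit of the averages $R^{-1}\int_0^RS_t\,dt$ along a sequence $R\to\infty$. The identity $S_{s+t}=S_s+T_sS_t$ gives
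\begin{equation}\label{coh}
T_tu-u=\int_0^tT_sf\,ds\qquad(t\in\R).
\end{equation}
So $\D u=f$. It remains to prove that $u$ is smooth.

\emph{The setting} (S). We use Mautner's argument. Let $\pi$ be the right regular representation on $L^2(\GG)\otimes V$. Let $Y$ be a root vector and $n_r=\exp rY$, and suppose that $a_{-t}n_ra_t=n_{re^{-\kappa t}}$ with $\kappa>0$. By (\ref{coh}),
\[
(\pi(n_r)-1)u=\pi(a_t)(\pi(n_{re^{-\kappa t}})-1)u-\int_0^t\pi(a_s)(\pi(n_{re^{-\kappa s}})-1)f\,ds .
\]
As $t\to\infty$ the first term on the right tends to zero. The remaining integral, taken over $[0,\infty)$, is a smooth function of $r$. Indeed, the $k$-th derivative of the integrand has norm at most $e^{-k\kappa s}\|Y^kf\|$. So $u$ is smooth along $\exp\R Y$. Letting $t\to-\infty$ instead, we get the same for the opposite roots.

Also, $u$ is smooth along $A$ by (\ref{coh}), and along $W$ by equivariance. A vector in a unitary representation which is smooth along the one--parameter groups of a basis of $\mathfrak g$ is a smooth vector \cite[Theorem 1.1]{Go}. Thus $u$ is $L^2$--smooth.

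\emph{The setting} (C). Here the usual regularity argument \cite{LMM,J} applies, because parallel transport is isometric. Let $v$ and $v'$ lie on one strong stable leaf. Transport forward along the orbit of $v'$, across to the orbit of $v$, and back along it. As the time tends to infinity, these maps converge exponentially to a unitary map $\Lambda:E_{v'}\to E_v$.

By the theorems of Lusin and Birkhoff there is a set of full measure with the following property: if $v$ and $v'$ belong to it, their orbits return simultaneously, at arbitrarily large times, to a compact set on which $u$ is continuous. For such $v,v'$, (\ref{coh}) gives
\[
u(v)-\Lambda u(v')=-\int_0^\infty\bigl(T_tf(v)-\Lambda\,T_tf(v')\bigr)\,dt .
\]
Both $\Lambda$ and this integral are uniformly smooth along the leaves. There is an analogous formula on strong unstable leaves. By absolute continuity and the local product structure, $u$ agrees almost everywhere with a H\"older section. This section is uniformly smooth along the stable, unstable and orbit foliations, so it is smooth by Journ\'e's theorem \cite{J}. \qed

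\section{The cohomological equation: the vanishing result}\label{s3}

From now on $d\ge3$.

\subsection{Solutions have finite degree}
This subsection follows \cite{GPSU}. Let $\Omega_m$ be the space of $L^2$--smooth sections over $SM$ which are spherical harmonics of degree $m$ on each unit sphere. An $L^2$--smooth section $u$ decomposes as $\sum u_m$ with $u_m\in\Omega_m$. We have $\D=\D_++\D_-$, where $\D_\pm:\Omega_m\to\Omega_{m\pm1}$.

For $u\in\Omega_m$ the Pestov identity with a connection \cite[\S3]{GPSU} reads
\begin{multline*}
(2m+d-1)\|\D_+u\|^2=(2m+d-3)\|\D_-u\|^2+\|\nabla^{\rm h}u\|^2\\
-(\mathcal R\nabla^{\rm v}u,\nabla^{\rm v}u)-(\mathcal Fu,\nabla^{\rm v}u).
\end{multline*}
Here $\nabla^{\rm h}$ and $\nabla^{\rm v}$ are the horizontal and vertical gradients, $\mathcal R$ is the Jacobi operator of $X$, and $\mathcal F$ is a bundle map which depends linearly on the curvature of $E$. The identity is obtained from local commutation relations by integration by parts. It therefore holds in (S) for compactly supported sections, and by density for $L^2$--smooth ones.

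Put $\lambda_m=m(m+d-2)$. Since $\|\nabla^{\rm v}u\|^2=\lambda_m\|u\|^2$, we obtain
\begin{equation}\label{pestov}
(2m+d-1)\|\D_+u\|^2\ge(2m+d-3)\|\D_-u\|^2+(a^2\lambda_m-\beta\sqrt{\lambda_m})\|u\|^2,
\end{equation}
where $\beta=\|\mathcal F\|_\infty$. In particular,
\begin{equation}\label{flat}
\text{if $E$ is flat and $m\ge1$, then $\D_+$ is injective on $\Omega_m$.}
\end{equation}

\begin{lemma}\label{finite}
If $u$ is $L^2$--smooth and $\D u$ has finite degree, then $u$ has finite degree.
\end{lemma}

\begin{proof}
For all large $m$ we have $\D_+u_m=-\D_-u_{m+2}$ and $a^2\lambda_m-\beta\sqrt{\lambda_m}\ge1$. Put $b_m=(2m+d-3)\|\D_-u_m\|^2$. Then (\ref{pestov}) gives
\[
b_{m+2}\ge b_m+\|u_m\|^2 .
\]
Differentiation in the base preserves the harmonic decomposition, and the derivative of $u$ in the base has a vertical gradient in $L^2$. Hence $\sum\lambda_m\|\D u_m\|^2<\infty$, and $b_m\to0$. Consequently $u_m=0$ for all large $m$.
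\end{proof}

\subsection{The null cone}
The elements of $\ker\D_+$ are the twisted conformal Killing tensors. We use their classical description by polynomials.

Every polynomial on $\C^d$ is congruent modulo $z\cdot z$ to a unique harmonic one. So the space $\mathcal H_m$ of spherical harmonics of degree $m$ is the degree $m$ part of the ring
\[
\mathcal H=\C[z_1,\dots,z_d]/(z\cdot z)
\]
of polynomials on the null cone. \emph{Since $d\ge3$, the ring $\mathcal H$ is an integral domain.}

An element $u\in\Omega_m$ thus becomes a field $U$ of $E$--valued polynomials on the null cones of $TX\otimes\C$. The equation $\D_+u=0$ becomes
\begin{equation}\label{null}
(\nabla_zU)(z)=0\qquad\text{for all null vectors }z .
\end{equation}

\begin{prop}\label{ckt}
In each of the cases {\rm(a)--(c)} of Theorem \ref{tomo}, every $u\in\Omega_m$ with $\D_+u=0$ is a parallel tensor. In particular, $\D u=0$.
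\end{prop}

\begin{proof}
\textbf{Case (a).} We combine Spencer's criterion for equations of finite type with unitarity. Regard $U$ as a $K$--equivariant function $\GG\to\mathcal H_m\otimes V$. Its scalar components are smooth vectors in $L^2(\GG)$, and they span a finite--dimensional $K$--invariant space $\mathcal M_0$.

Let $Y_1,\dots,Y_d$ be an orthonormal basis of $\mathfrak p$. Let $\sigma_r:\mathcal H_m\otimes V\to\mathcal H_{m+1}\otimes V$ be multiplication by $z_r$. Then (\ref{null}) says that
\begin{equation}\label{rel}
\sum_r\sigma_rY_rU=0 .
\end{equation}

Filter $\mathcal M=U(\mathfrak g)\mathcal M_0$ by the order of differentiation. Since $\mathfrak k\mathcal M_0\subset\mathcal M_0$, the Poincar\'e--Birkhoff--Witt theorem shows that $\operatorname{gr}\mathcal M$ is generated by $\mathcal M_0$ as a module over the polynomial ring $\C[Y_1,\dots,Y_d]$. By (\ref{rel}) and Cramer's rule, this module is annihilated by the maximal minors of the matrix $\sum\sigma_rY_r$.

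For $\xi\in\C^d\setminus\{0\}$, the map $\sum\sigma_r\xi_r$ is multiplication by a non--zero element of the domain $\mathcal H$, and so is injective. Thus the minors have no common zero other than the origin. By the Nullstellensatz, all monomials of high degree annihilate $\operatorname{gr}\mathcal M$. Hence $\mathcal M$ is finite--dimensional.

The algebra $\mathfrak g$ acts on $\mathcal M$ by skew--Hermitian operators. Being simple and non--compact, it acts trivially. So $U$ is constant on $G$, and therefore parallel.

\textbf{Case (b).} For $m=0$ the equation (\ref{null}) says that $u$ is parallel. Let $m\ge1$, and put
\[
U^*(z)=\overline{U(\bar z)} .
\]
This is a field of polynomials of degree $m$ with values in $\bar E$. It satisfies (\ref{null}), since $(\nabla_zU^*)(z)$ is the conjugate of $(\nabla_{\bar z}U)(\bar z)$.

By the Leibniz rule, $U(z)\otimes U^*(z)$ is a solution of (\ref{null}) of degree $2m$ with values in $E\otimes\bar E$. This bundle is flat, so the product vanishes by (\ref{flat}). As $\mathcal H$ is a domain, $U=0$.

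\textbf{Case (c).} Passing to a double cover, we may assume that $M$ is oriented, and hence spin. Let $\Sigma$ be the spinor bundle, with its parallel symplectic form $\varepsilon$ and its parallel quaternionic structure $J$. Then $TM\otimes\C=\operatorname{Sym}^2\Sigma$. The null vectors are the squares $s^2$, and $(Js)^2=\pm\overline{s^2}$. Decomposing $E$, we may assume that $E=\operatorname{Sym}^j\Sigma^*$.

Now $U$ is a field of polynomials $U(s,s')$ of bidegree $(2m,j)$, and
\[
(\nabla_{s^2}U)(s,s')=0 .
\]
Suppose that $U\ne0$. Let $\varepsilon(s,s')^r$ be the highest power of $\varepsilon$ which divides $U$ at every point of $M$, and write $U=\varepsilon^rU'$. Then $U'$ is smooth and satisfies the same equation.

Put $\psi(s)=U'(s,s)$. This is a field of polynomials of degree $p=2m+j-2r$ with $(\nabla_{s^2}\psi)(s)=0$. It is not identically zero, by the choice of $r$. The field $\psi^*(s)=\overline{\psi(Js)}$ satisfies the same equation. So $\psi\psi^*$, regarded as a polynomial in $z=s^2$, is a non--zero scalar solution of (\ref{null}) of degree $p$. By (\ref{flat}), $p=0$.

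Since $r\le2m$ and $r\le j$, it follows that $r=2m=j$. Thus $U'$ is a function on $M$ which is annihilated by all null vectors, and so is constant. Hence $U$ is a constant multiple of $\varepsilon^j$, which is parallel.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{tomo}}\label{end}

Let $f$ be as in Theorem \ref{tomo}. By Theorem \ref{liv} and Lemma \ref{finite}, $f=\D u$ with $u=u_0+\dots+u_r$ for some $r$. Suppose that $r\ge m$. Then the component of degree $r+1$ of the equation is $\D_+u_r=0$. By Proposition \ref{ckt}, $\D u_r=0$, so we may replace $u$ by $u-u_r$. Repeating this, we reach a solution of degree at most $m-1$. For $m=0$ this means that $f=0$. Theorem \ref{tomo} is proved.

In Theorem \ref{main} we have $\dim G/K\ge3$. Suppose that $F\in\mathcal S$ is orthogonal to all $\Theta_{\g,e}$ for which $\g$ has translation length at least $L$. By (\ref{formula}), the periods of $F$ along these elements vanish. Its other periods are at most $L\|F\|_\infty$. Since $F$ is a regular section over $M$, Theorem \ref{tomo}(a) gives $F=0$. This proves Theorem \ref{main}.

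Corollary \ref{kahler} follows in the same way from Theorem \ref{tomo}(b), applied to the Chern connection. \qed

\begin{remarks}
1. The group $SL(2,\R)$ is a true exception. If $F\ne0$ is the lift of a holomorphic cusp form of even weight $k$, then $\D F$ is a non--zero cusp form of weight $k+2$. All holonomies are trivial, so all periods of $\D F$ vanish. The proof breaks down because the null cone in dimension two is reducible.

2. Theorem \ref{tomo} is false for arbitrary unitary bundles over any closed negatively curved $M$. Give $E=(TM\otimes\C)\oplus\C$ the unitary connection
\[
\nabla'_v(Y,\phi)=(\nabla_vY-\phi v,\ d\phi(v)+\la Y,v\ra).
\]
The section $u(v)=(v,0)$ satisfies $\D u=(0,1)$. By (\ref{conv}), the non--zero section $(0,1)$ over $M$ has bounded periods.

3. We do not know whether case (c) extends to higher dimensions. Nor does our proof bound the lengths of the geodesics needed in a finite spanning set.
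\end{remarks}

\end{document}
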